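\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\C}{\mathbb C}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\id}{\mathrm{id}}

\title{The Bers boundary is self-similar at pseudo-Anosov fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture, going back to McMullen, that the Bers boundary is asymptotically self-similar at the fixed points of pseudo-Anosov mapping classes. The result holds for all surfaces of finite type. The magnified Bers embeddings converge exponentially fast, uniformly up to the boundary, to an embedding of Teichm\"uller space in $\C^n$. The limit is independent of the base point and turns the mapping class into a polynomial automorphism. In dimension one, the mapping class is $C^{1+\alpha}$-conformal at its fixed point.
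\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Results}
Let $\T$ be the Teichm\"uller space of type $(g,m)$, of dimension $n=3g-3+m\ge1$. Miyachi \cite{Mi15} proved that extremal length functions are log-plurisubharmonic and recovered the hyperconvexity of $\T$. He then developed pluripotential theory on Bers slices \cite{Mi18,Mi23}, with the aim of approaching two conjectures. One says that the Bers boundary is fractal. The other says that it is self-similar at the fixed points of pseudo-Anosov mapping classes (cf. \cite[\S1]{Mi23}, \cite[Chapter 10, Problem 7]{Mc} and \cite{KSWY}). We prove the second conjecture.

For $X\in\T$, let $\beta_X\colon\T\to\mathcal Q_X\cong\C^n$ be the Bers embedding, and put $B_X=\beta_X(\T)$. Fix a pseudo-Anosov mapping class $\psi$. Its attracting fixed point on the Bers boundary is
$$b_X=\lim_{k\to\infty}\beta_X(\psi^kY)\in\partial B_X,$$
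which does not depend on $Y\in\T$.

For $A,A'\subset\C^n$, let $d_r(A,A')$ be the infimum of those $\delta$ such that every point of norm at most $r$ in either set lies within $\delta$ of the other set.

\begin{theorem}[Self-similarity]\label{thm:main}
There are a polynomial automorphism $P$ of $\C^n$, whose iterates converge locally uniformly to $0$, a holomorphic embedding $e\colon\T\to\C^n-\{0\}$ with
$$e\circ\psi=P\circ e,$$
and a constant $\theta<1$, with the following property. Let $\Omega=e(\T)$. For every $X\in\T$ there is a biholomorphism $\Theta$ from a neighborhood of $0\in\C^n$ onto a neighborhood of $b_X$, with $\Theta(0)=b_X$, such that
$$
d_r\big(P^{-k}\Theta^{-1}(B_X),\,\Omega\big)=O(\theta^k),\qquad
d_r\big(P^{-k}\Theta^{-1}(\partial B_X),\,\partial\Omega\big)=O(\theta^k)
$$
as $k\to\infty$, for every $r>0$.
\end{theorem}

The limit $\partial\Omega$ is exactly invariant under $P$, and it is the same for all base points $X$. The eigenvalues of $DP(0)$ are the eigenvalues of modulus less than one of $\psi$, acting on the tangent space of the character variety at the fiber group of the mapping torus.

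Theorem \ref{thm:main} follows from a statement about the embeddings themselves. Let $\lambda^+$ and $\lambda^-$ be the attracting and repelling measured laminations of $\psi$, and let $\ell_Y$ denote hyperbolic length. Put
$$
\varphi(Y)=\frac{\ell_Y(\lambda^+)}{\ell_Y(\lambda^-)},\qquad
e_k=P^{-k}\circ\Theta^{-1}\circ\beta_X\circ\psi^k,
$$
where $e_k$ is defined wherever the composition makes sense.

\begin{theorem}[Convergence up to the boundary]\label{thm:uniform}
The data in Theorem \ref{thm:main} can be chosen so that the following hold.
\begin{enumerate}
\item For every $M>0$, the map $e$ is bounded on $\{\varphi\le M\}$, the map $e_k$ is defined there for large $k$, and
$$\sup_{\varphi(Y)\le M}|e_k(Y)-e(Y)|=O(\theta^k).$$
\item For every $r>0$ there is $M$ such that, for all large $k$, each of the conditions $|e(Y)|\le r$ and $|e_k(Y)|\le r$ implies $\varphi(Y)\le M$.
\end{enumerate}
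\end{theorem}

The closure of $\{\varphi\le M\}$ in the Thurston compactification contains all of the boundary outside a neighborhood of $\lambda^-$. Thus (1) is much stronger than convergence on compact sets.

\subsection{Conformality in dimension one}
When $n=1$, the map $P$ is linear, and no change of coordinates is needed.

\begin{corollary}[Asymptotic conformality]\label{cor:one}
Let $n=1$ and write $P(w)=w/\mu$. For each $X$ there is $c\ne0$ such that $\mu^k(\partial B_X-b_X)$ converges to $c\,\partial\Omega$, exponentially fast with respect to every $d_r$. Moreover, there is $\alpha>0$ such that
$$
\beta_X(\psi Y)-b_X=\mu^{-1}\big(\beta_X(Y)-b_X\big)+O\big(|\beta_X(Y)-b_X|^{1+\alpha}\big)
$$
as $\beta_X(Y)\to b_X$ in an arbitrary manner.
\end{corollary}

When $n\ge2$, self-similarity has to be understood with respect to the contraction $P$. In \S\ref{sec:examples} we show that $P$ cannot in general be replaced by a Euclidean similarity in Theorem \ref{thm:uniform}.

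\subsection{Stein domains in Hopf manifolds}
The quotient $(\C^n-\{0\})/\langle P\rangle$ is a compact complex manifold. It is a torus if $n=1$ and a Hopf manifold otherwise. Combining Theorem \ref{thm:main} with the plurisubharmonicity of extremal length, we obtain the following.

\begin{corollary}[Cyclic quotients]\label{cor:hopf}
The manifold $\T/\langle\psi\rangle$ is biholomorphic to a Stein domain in $(\C^n-\{0\})/\langle P\rangle$.
\end{corollary}

\subsection{Earlier work}
McMullen \cite{Mc} introduced the view of $\psi$ as a renormalization operator and proved the convergence of its iteration. Kapovich \cite{Ka} proved, for closed surfaces, that the fiber group is a hyperbolic fixed point on the character variety. Cantat \cite{Ca} studied this fixed point and its stable manifold for the punctured torus. The conjecture is supported by the computer pictures in \cite{KSWY}. Its counterpart for the Mandelbrot set belongs to Lyubich's work \cite{Ly}.

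Hyperbolicity alone leaves two difficulties. First, it describes the ambient space of the Bers slice, but does not say which points of that space belong to the slice. We settle this with an energy inequality that is uniform in the top conformal structure (\S\ref{sec:energy}). The use of the Weitzenb\"ock formula to prove such inflexibility estimates is due to Brock and Bromberg \cite{BB}, following Hodgson and Kerckhoff \cite{HK}. The version needed here must also allow cusps.

Second, in higher dimension the eigenvalues can have different moduli, and the naive limit defining $\Theta$ need not converge. We construct $\Theta$ by the Lyapunov--Perron method in a space of holomorphic maps (Lemma \ref{lem:conjugacy}).

We do not address the first conjecture, on the dimension of the Bers boundary.

\section{Notation}

\subsection{Pseudo-Anosov maps}
Let $\Sigma$ be the oriented reference surface and $\pi=\pi_1(\Sigma)$. Let $K>1$ be the dilatation of $\psi$, so that $\psi\lambda^\pm=K^{\pm1}\lambda^\pm$.

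The laminations $\lambda^\pm$ are filling and uniquely ergodic. Hence $\varphi$ extends continuously to the Thurston compactification $\overline\T$ by $\varphi([Z])=i(Z,\lambda^+)/i(Z,\lambda^-)\in[0,\infty]$, and
$$
\varphi^{-1}(0)=\{\lambda^+\},\qquad \varphi^{-1}(\infty)=\{\lambda^-\},\qquad \varphi\circ\psi=K^{-2}\varphi .
$$
In particular, $Y\to\lambda^+$ if and only if $\varphi(Y)\to0$, and $Y\to\lambda^-$ if and only if $\varphi(Y)\to\infty$.

\subsection{Representations and projective structures}
Let $\X$ be the space of conjugacy classes of non-elementary representations $\pi\to\mathrm{PSL}_2(\C)$ under which peripheral elements are parabolic. It is a complex manifold of dimension $2n$. Its tangent space at $\rho$ consists of the classes in $H^1(\pi,\Ad\rho)$ that vanish on the peripheral subgroups.

A mapping class $\Phi$ acts biholomorphically on $\X$ by $\Phi\rho=\rho\circ\Phi_*^{-1}$. If $\rho$ is discrete and faithful, we write $N_\rho$ for the quotient hyperbolic manifold. We identify $N_{\Phi\rho}$ with $N_\rho$.

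Let $Q(X,Y)\in\X$ be the quasifuchsian representation with top conformal boundary $Y$ and bottom conformal boundary the mirror image of $X$. It is holomorphic in $Y$ and antiholomorphic in $X$, and $\Phi Q(X,Y)=Q(\Phi X,\Phi Y)$.

The space $\mathcal Q_X$ consists of the integrable holomorphic quadratic differentials on the mirror image of $X$. These define projective structures, whose holonomy map satisfies $\hol_X\circ\beta_X=Q(X,\cdot)$. The map $\hol_X$ is injective \cite{Kr}. The holonomy map on the total space $\bigcup_X\mathcal Q_X$ is a local diffeomorphism to $\X$ \cite{Hu,Lu}. We use these facts only near the closures of the Bers slices.

\subsection{Limits of quasifuchsian groups}
We use three known results.

\smallskip
(A) \emph{The map $Q$ extends continuously to $(\T\cup\{\lambda^-\})\times(\T\cup\{\lambda^+\})$.} The value at $(X,Y)$ is the Kleinian group without accidental parabolics whose bottom and top end invariants are $X$ and $Y$. The point $\rho_\psi=Q(\lambda^-,\lambda^+)$ is the fiber group of the mapping torus of $\psi$. This follows from the double limit theorem \cite{Th}, the continuity of length and of end invariants \cite{Br,BBCM}, and the ending lamination theorem \cite{BCM}.

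\smallskip
(B) \emph{Suppose that $X_j\to X$ in $\T\cup\{\lambda^-\}$, that $Y_j\in\T$ tends to $Z\in\overline\T$, and that $Q(X_j,Y_j)\to Q(X,\lambda^+)$. Then $Z=\lambda^+$ or $Z=X=\lambda^-$.} Indeed, (A) excludes $Z\in\T$. A lamination $Z$ has length zero in the limit group \cite{Th,Br}, so it is an ending lamination of that group.

\smallskip
(C) \emph{Quasifuchsian representations that converge to $\rho_\psi$ converge strongly} \cite[Corollary 6.1]{Oh}. Thus each compact subset of $N_{\rho_\psi}$ embeds in the approximating manifolds, by maps whose lifts to $\mathbb H^3$ tend smoothly to the identity. These maps may be taken to respect the standard cusp neighborhoods.

\smallskip
Put
$$R=\psi^{-1}\colon\X\to\X,\qquad \sigma(X)=Q(X,\lambda^+),\qquad \tau(Y)=Q(\lambda^-,Y).$$
Then $R\rho_\psi=\rho_\psi$ and $\hol_X(b_X)=\sigma(X)$. By (A), $\beta_X(Y)\to b_X$ as $Y\to\lambda^+$.

The map $X\mapsto b_X$ is a locally uniform limit of the antiholomorphic sections $X\mapsto\beta_X(\psi^kY)$. Since holonomy is a local diffeomorphism, $\sigma$ is an immersion, and \emph{it is transverse to $\hol_X(\mathcal Q_X)$ at $\sigma(X)$}. In the same way, $\tau$ is a holomorphic immersion. It is injective because $Y$ is the conformal boundary of $\tau(Y)$.

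\subsection{Twisted forms}
For a hyperbolic manifold $N=N_\rho$, let $E\to N$ be the flat $\mathfrak{sl}_2(\C)$-bundle defined by $\Ad\rho$. We give it the canonical metric, for which the norm at $p\in\mathbb H^3$ is invariant under the stabilizer of $p$. Forms take values in $E$, and $\|\cdot\|$ is the $L^2$-norm.

The Weitzenb\"ock formula gives a universal constant $C$ such that
\begin{equation}\label{eq:weitz}
\|\zeta\|^2\le C\big(\|d\zeta\|^2+\|d^*\zeta\|^2\big)
\end{equation}
for all compactly supported smooth $1$-forms $\zeta$ (cf. \cite[\S1]{HK}).

\begin{lemma}[Distance to exact forms]\label{lem:hodge}
Let $\zeta$ be a smooth $1$-form with $\zeta,d\zeta\in L^2$. Then $\zeta=\zeta'+\zeta''$, where both summands are smooth, $\zeta'$ is an $L^2$-limit of exact forms, and $\|\zeta''\|^2\le C\|d\zeta\|^2$.
\end{lemma}

\begin{proof}
Let $\zeta'$ be the orthogonal projection of $\zeta$ to the closure of $dC_c^\infty(N,E)$. Then $d^*\zeta''=0$ and $d\zeta''=d\zeta$, so $\zeta''$ is smooth. Multiply $\zeta''$ by cut-off functions that exhaust $N$ and whose gradients tend uniformly to zero, and apply \eqref{eq:weitz}.
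\end{proof}

\section{An energy inequality}\label{sec:energy}

\subsection{Collars}
Let $\mathcal C\subset N_\rho$ be the union of the closed standard cusp neighborhoods, and let $N_\rho^0$ be the closure of its complement. Write $N^0_{\rho_\psi}=\Sigma_0\times\mathbb R$, where $\Sigma_0$ is compact and the deck transformation $T$ of the mapping torus raises the second coordinate by one. Put $W=\Sigma_0\times[0,1/2]$.

By (C), there is a neighborhood $U$ of $\rho_\psi$ with the following property. For each $\rho\in U$ that is quasifuchsian or equal to $\rho_\psi$, there is a marking-preserving $2$-bi-Lipschitz embedding
$$f_\rho\colon\Sigma_0\times[-1,2]\to N_\rho^0,$$
which sends $\partial\Sigma_0\times[-1,2]$ into $\partial\mathcal C$. The lift of $f_\rho$ tends to the identity as $\rho\to\rho_\psi$. The \emph{collar} $W(\rho)=f_\rho(W)$ separates $N_\rho^0$ into a part below it and a part above it.

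The curves $\psi^k\gamma$ exit the top end of $N_{\rho_\psi}$ as $k\to+\infty$. Hence $W(R\rho_\psi)=T(W)$. For $\rho$ near $\rho_\psi$, the collar $W(R\rho)\subset N_\rho$ is therefore close to $f_\rho(T(W))$. After shrinking $U$, we conclude:
\begin{equation}\label{eq:order}
W(R\rho)\text{ lies above }W(\rho)\text{ and is disjoint from it, whenever }\rho,R\rho\in U .
\end{equation}

Choose representatives of the classes in $U$ by a local section. For $v\in H^1(\pi,\Ad\rho)$, let $|v|$ be the least possible size, on a fixed finite generating set, of a cocycle representing $v$. On $T_\rho\X$ this norm is uniformly comparable to a coordinate norm. The following two facts hold with a constant $C$ independent of $\rho\in U$.

\smallskip
(i) \emph{Every $v\in T_\rho\X$ is represented on $W(\rho)$ by a closed form $\alpha$ that vanishes near $\partial\mathcal C$ and satisfies $\|\alpha\|\le C|v|$.} To see this, take a cocycle of size $|v|$. On each peripheral subgroup it is the coboundary of an element of size $O(|v|)$, because the peripheral generators stay near fixed parabolic elements. A fixed partition of unity now produces $\alpha$.

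\smallskip
(ii) \emph{The class $v$ of any closed form $\alpha$ on $W(\rho)$ satisfies $|v|\le C\|\alpha\|$.} To see this, take a primitive of $\alpha$ on the universal cover. Apply the Poincar\'e inequality on a fixed compact connected domain that contains a fundamental domain and its translates by the generators. After subtracting its mean, the primitive has norm $O(\|\alpha\|)$ there, and this bounds its cocycle.

\subsection{Representatives}

\begin{lemma}[Deformations of the bottom]\label{lem:bottom}
Let $\rho=Q(X,Y)$ with $X,Y\in\T$, and let $v$ be tangent to $Q(\cdot,Y)$ at $\rho$. Then $v$ is represented by a bounded smooth closed form $\omega$ on $N_\rho$. This form is square integrable on the top end and on every bounded-distance neighborhood of the convex core.
\end{lemma}

\begin{proof}
The class $v$ is the cocycle of a continuous vector field $V$ on the sphere. Here $\nu=\bar\partial V$ is a bounded invariant Beltrami differential that vanishes outside the bottom domain of discontinuity.

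For $p\in\mathbb H^3$, let $\xi(p)\in\mathfrak{sl}_2(\C)$ be the $L^2$-orthogonal projection of $V$ to the conformal vector fields, with respect to the round metric seen from $p$. This construction is M\"obius equivariant and fixes conformal vector fields. Hence $\omega=d\xi$ descends to $N_\rho$ and represents $v$.

The value $\omega(p)$ is the integral of $V$ against a smooth kernel, and it vanishes when $V\in\ker\bar\partial$. By ellipticity of $\bar\partial$, it is also the integral of $\nu$ against a smooth kernel. Equivariance gives
$$|\omega(p)|\le C\int|\nu|\,dm_p,$$
where $m_p$ is the visual probability measure. Thus $\omega$ is bounded.

Suppose that $p$ lies in the top end at distance $d$ from the convex hull. The bottom domain lies behind the nearest support plane, so $|\omega(p)|=O(e^{-2d})$. Since $N_\rho$ is geometrically finite, the $d$-neighborhood of its convex core has volume $O(e^{2d})$. The lemma follows.
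\end{proof}

Write a cusp neighborhood as $\{(x+iy,t):t\ge1\}$ modulo $A(z)=z+c$, where $c>0$. A \emph{wedge} is a subset of the form $\{t\ge1,\ |y|\le at\}$. It has finite volume and lies within bounded distance of a vertical ray.

\begin{lemma}[Primitives in a cusp]\label{lem:cusp}
If $\xi$ is a section of $E$ over a cusp neighborhood and $d\xi$ is bounded, then $\xi$ is bounded on every wedge.
\end{lemma}

\begin{proof}
It suffices to bound $\xi$ on the ray $z=0$. Write $\xi=\xi_1E_++\xi_2H+\xi_3E_-$ in the standard basis of $\mathfrak{sl}_2(\C)$. At height $t$ these basis vectors are orthogonal, with norms comparable to $t^{-1}$, $1$ and $t$.

The loop around the cusp has length $c/t$. Integrating $d\xi$ along it shows that
$$\Ad(A)\xi-\xi=c\,\xi_3H-(2c\,\xi_2+c^2\xi_3)E_+$$
has norm $O(1/t)$. Hence $\xi_3=O(1/t)$ and $\xi_2=O(1)$. Along the ray, the bound on $d\xi$ gives $\partial_t\xi_1=O(1)$, so $\xi_1=O(t)$. All three terms of $\xi$ are therefore bounded.
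\end{proof}

\subsection{The inequality}

\begin{proposition}[Energy inequality]\label{prop:energy}
There is a constant $C_0$ with the following property. Let $\rho,R\rho,\dots,R^l\rho\in U$, let $v\in T_\rho\X$, and put $a_j=|DR^jv|^2$.
\begin{enumerate}
\item If $\rho=\rho_\psi$, then $\sum_{0<j<l}a_j\le C_0(a_0+a_l)$.
\item If $\rho=Q(X,Y)$ with $X,Y\in\T$, and $v$ is tangent to $Q(\cdot,Y)$, then $\sum_{0<j\le l}a_j\le C_0a_0$. Consequently,
\begin{equation}\label{eq:decay}
a_l\le(1+C_0)\Big(\frac{C_0}{1+C_0}\Big)^l a_0 .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:order}, the collars $W_j=W(R^j\rho)$ are disjoint in $N=N_\rho$ and are stacked in the order of their indices. The vectors $DR^jv$ all define the same class in $H^1(N,E)$. Represent it by a closed form $\omega$. In case (1), choose $\omega$ to vanish on $\mathcal C$. In case (2), take the form of Lemma \ref{lem:bottom}.

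Fix $j$. Take a representative $\alpha_j$ on $W_j$ as in (i), and extend it by zero to $\mathcal C$. Then $\omega-\alpha_j=d\xi_j$ for a section $\xi_j$ over $W_j\cup\mathcal C$.

Choose a smooth function $\chi_j\colon N\to[0,1]$ as follows. On $N^0_\rho$ it equals $0$ below $W_j$ and $1$ above $W_j$, and $|d\chi_j|$ is bounded on $W_j$ by a uniform constant. In each cusp, extend it so that it is a step-like function of $y/t$ for $t\ge2$. There $d\chi_j$ is bounded and supported in a wedge. Put
$$\zeta_j=\chi_j\omega+\xi_j\,d\chi_j .$$
By Lemma \ref{lem:cusp}, the second term is in $L^2$. Moreover,
$$d\zeta_j=d\chi_j\wedge(\omega-d\xi_j)=d\chi_j\wedge\alpha_j .$$
This form is supported in $W_j$ and satisfies $\|d\zeta_j\|^2\le Ca_j$, with a uniform constant.

In case (1), put $\zeta=\zeta_0-\zeta_l$. It is in $L^2$, because $(\chi_0-\chi_l)\omega$ has compact support.

In case (2), put $\zeta=\zeta_0$. The support of $d\chi_0$ lies within bounded distance of the convex core. So $\chi_0$ vanishes on the part of the bottom end that is sufficiently far from the core. By Lemma \ref{lem:bottom}, $\zeta\in L^2$.

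In both cases, $\zeta=\omega$ on every collar $W_j$ that appears in the sum to be estimated. Decompose $\zeta=\zeta'+\zeta''$ as in Lemma \ref{lem:hodge}. By (ii), the class of $\zeta'$ on $W_j$ is zero. Thus $\zeta''$ is closed on $W_j$ and represents $DR^jv$ there. Applying (ii) again, and using that the collars are disjoint, we get
$$\sum_ja_j\le C\sum_j\int_{W_j}|\zeta''|^2\le C\|\zeta''\|^2\le C'\|d\zeta\|^2 .$$
This proves both inequalities for the sums.

Finally, in case (2) put $S_i=\sum_{i\le j\le l}a_j$. The inequality applies to $R^i\rho$ and $DR^iv$, and gives $S_{i+1}\le C_0(S_i-S_{i+1})$. Together with $S_0\le(1+C_0)a_0$, this yields \eqref{eq:decay}.
\end{proof}

\section{Dynamics near the fiber group}

\subsection{Local coordinates}
For closed surfaces, the following is Kapovich's theorem \cite{Ka}.

\begin{proposition}[Hyperbolicity]\label{prop:hyp}
The point $\rho_\psi$ is a hyperbolic fixed point of $R$. Its stable and unstable manifolds have complex dimension $n$.
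\end{proposition}

\begin{proof}
An eigenvector whose eigenvalue has modulus one would make $a_j$ constant in Proposition \ref{prop:energy}(1). This is impossible for large $l$.

By (A), $R^k\circ\sigma$ and $R^{-k}\circ\tau$ converge locally uniformly to $\rho_\psi$. Hence the stable manifold contains the immersed image of $\sigma$, and the unstable manifold contains that of $\tau$. Both have dimension at least $n$, and $\dim\X=2n$.
\end{proof}

On the local unstable manifold, $R^{-1}$ is a holomorphic contraction. By the Poincar\'e--Dulac theorem (cf. \cite[Appendix]{RR}), it is conjugate to a polynomial automorphism $P$ of $\C^n$ whose iterates converge locally uniformly to $0$.

Choose holomorphic coordinates $(u,s)\in\C^n\times\C^n$ centered at $\rho_\psi$. We arrange that the local unstable manifold is $\{s=0\}$, that the local stable manifold is $\{u=0\}$, and that
$$R^{-1}(u,0)=(P(u),0).$$
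Use Hermitian norms adapted to $DR$, and let $D_t$ be the ball of radius $t$. After rescaling, we may assume the following for some $\kappa<1$ with $\kappa^2\ge C_0/(1+C_0)$:
\begin{itemize}
\item the box $V=D_4\times D_4$ is relatively compact in $U$;
\item $|P(u)|\le\kappa|u|$ on $D_4$;
\item $R$ multiplies $|s|$ by at most $\kappa$ on $V$.
\end{itemize}

By (A), we can fix $\varepsilon>0$ such that
\begin{equation}\label{eq:eps}
Q(X',Y)\in D_{1/4}\times D_4\quad\text{whenever }\varphi(X')>1/\varepsilon\text{ and }\varphi(Y)<\varepsilon .
\end{equation}
None of these choices involves the base point $X$, which we fix from now on.

\begin{lemma}[Uniform convergence of slices]\label{lem:slices}
For all large $k$,
$$\sup_{Y\in\T,\ \varphi(Y)<\varepsilon}|Q(\psi^{-k}X,Y)-\tau(Y)|=O(\kappa^k).$$
\end{lemma}

\begin{proof}
Take a smooth path from $X$ to $\psi^{-1}X$. Apply $\psi^{-p}$ to it, with $p$ so large that the resulting path $X_t$, $0\le t\le1$, lies in $\{\varphi>1/\varepsilon\}$. By \eqref{eq:eps} and Cauchy's estimate, $|\partial_tQ(X_t,Y')|$ is bounded uniformly in $t$ and in $Y'$ with $\varphi(Y')<\varepsilon$.

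Let $\varphi(Y)<\varepsilon$ and $l\ge0$, and put $\rho=Q(X_t,\psi^lY)$. For $0\le j\le l$, \eqref{eq:eps} gives
$$R^j\rho=Q(\psi^{-j}X_t,\psi^{l-j}Y)\in V .$$
Hence \eqref{eq:decay} implies $|\partial_tQ(\psi^{-l}X_t,Y)|\le C\kappa^l$, with $C$ independent of $Y$. Integrate over $t$, sum over $l\ge k-p$, and use (A) to identify the limit.
\end{proof}

\subsection{The Bers slice as a sequence of graphs}
Let $\Lambda$ be the image under $\hol_X$ of a small neighborhood of $b_X$. It is transverse to the stable manifold at $\sigma(X)$, since the image of $\sigma$ is open in that manifold.

We apply the inclination lemma and the graph transform (cf. \cite[Chapter 2]{PM}). For large $k$, the submanifold $R^k\Lambda$ contains a holomorphic graph
$$\Gamma_k=\{(u,g_k(u)):u\in D_4\},$$
and these graphs satisfy
\begin{equation}\label{eq:graphs}
R(\Gamma_k)\cap V=\Gamma_{k+1},\qquad (0,g_k(0))=\sigma(\psi^{-k}X),\qquad \sup|g_k|=O(\kappa^k).
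\end{equation}

Define $\iota_k\colon D_4\to\mathcal Q_X$ and $G_k\colon D_4\to D_4$ by
$$
\hol_X(\iota_k(u))=R^{-k}(u,g_k(u)),\qquad \iota_{k+1}=\iota_k\circ G_k .
$$
Each $\iota_k$ is a biholomorphism onto a neighborhood of $b_X$. The point $G_k(u)$ is the first coordinate of $R^{-1}(u,g_{k+1}(u))$. Therefore
$$G_k(0)=0,\qquad \sup_{D_4}|G_k-P|=O(\kappa^k).$$

\begin{lemma}[Asymptotic conjugacy]\label{lem:conjugacy}
There is $\theta\in(\kappa,1)$, independent of $X$, with the following property. For some $k_1$, there are holomorphic maps $h_k\colon D_2\to D_3$, $k\ge k_1$, such that
$$h_k(0)=0,\qquad \sup_{D_2}|h_k-\id|\le\theta^k,\qquad G_k\circ h_{k+1}=h_k\circ P .$$
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the Banach space of bounded holomorphic maps $\eta\colon D_2\to\C^n$ with $\eta(0)=0$. For large $k$, the inverse $G_k^{-1}$ is defined on $P(D_3)$ and differs there from $P^{-1}$ by $O(\kappa^k)$. Put
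$$
F_k(\eta)=G_k^{-1}\circ(\id+\eta)\circ P-\id,\qquad
F(\eta)=P^{-1}\circ(\id+\eta)\circ P-\id .
$$
These are bounded holomorphic maps from a fixed ball about $0\in\mathcal B$ to $\mathcal B$. They satisfy $F(0)=0$ and $F_k-F=O(\kappa^k)$. We must solve $\eta_{k+1}=F_k(\eta_k)$ with $\|\eta_k\|\le\theta^k$; then $h_k=\id+\eta_k$.

The derivative $L=DF(0)$ is given by $L\eta=(DP)^{-1}\cdot(\eta\circ P)$. It is a compact operator, because $P(D_2)$ is relatively compact in $D_2$. We may therefore choose $\theta\in(\kappa,1)$ so that the circle of radius $\theta$ misses the spectrum of $L$. Let $\Pi_-$ and $\Pi_+$ be the spectral projections for the inside and the outside of this circle. The operator $L$ is invertible on the range of $\Pi_+$.

Write $F_k=L+H_k$. On the ball $\|\eta\|\le\theta^k$, the map $H_k$ has norm $O(\kappa^k+\theta^{2k})$ and Lipschitz constant $O(\theta^k)$. Consider the equation
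$$
\eta_k=\sum_{k_1\le j<k}L^{k-1-j}\Pi_-H_j(\eta_j)-\sum_{j\ge k}L^{k-1-j}\Pi_+H_j(\eta_j)
$$
in the space of sequences with norm $\sup_{k\ge k_1}\theta^{-k}\|\eta_k\|$.

By the choice of $\theta$, the linear operator that sends $(H_j(\eta_j))_j$ to the right-hand side is bounded independently of $k_1$. For large $k_1$, the right-hand side is therefore a contraction of the closed unit ball into itself. Its fixed point satisfies $\eta_{k+1}=L\eta_k+H_k(\eta_k)$, as required.
\end{proof}

\section{Self-similarity}

\subsection{The chart and the limit embedding}
Increase $k_1$ so that, for $k\ge k_1$, the map $h_k$ is injective on $D_1$ and $h_k(D_1)\supset D_{1/2}$. Define
$$\Theta=\iota_{k_1}\circ h_{k_1}\circ P^{-k_1}\quad\text{on }P^{k_1}(D_1).$$
This is a biholomorphism onto a neighborhood of $b_X$, and $\Theta(0)=b_X$.

By Lemma \ref{lem:conjugacy}, $\iota_{k+1}\circ h_{k+1}=\iota_k\circ h_k\circ P$. Hence $\Theta\circ P^k=\iota_k\circ h_k$ on $D_1$ for all $k\ge k_1$. Since $\hol_X$ is injective, for $w\in D_1$ and $k\ge k_1$ we obtain
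\begin{equation}\label{eq:dictionary}
e_k(Y)=w\iff Q(\psi^{-k}X,Y)=\big(h_k(w),g_k(h_k(w))\big).
\end{equation}
The definition of $e_k$ also gives
\begin{equation}\label{eq:shift}
e_{k-1}\circ\psi=P\circ e_k .
\end{equation}

If $\varphi(Y)<\varepsilon$, then $R^{-j}\tau(Y)=\tau(\psi^jY)\in V$ for all $j\ge0$. So $\tau(Y)$ lies on the local unstable manifold, and we define $e(Y)$ by
$$\tau(Y)=(e(Y),0).$$
We have $e\circ\psi=P\circ e$ on this set. Thus $e=P^{-i}\circ e\circ\psi^i$, with $i$ large, extends $e$ to all of $\T$.

The map $e$ is holomorphic and injective, and it omits $0$ because $\tau(Y)\ne\rho_\psi$. It does not depend on $X$. The identity $\tau(Y)=(e(Y),0)$ continues to hold whenever $e(Y)\in D_4$.

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
(1) Suppose first that $\varphi(Y)<\varepsilon$. Fix $p\ge k_1$ with $\varphi(\psi^{-p}X)>1/\varepsilon$.

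As $k\to\infty$, the points $\beta_X(\psi^kY)$ tend to $b_X$ uniformly in such $Y$. For large $k$ they lie in $\iota_p(D_4)$, which means that
$$Q(\psi^{-p}X,\psi^{k-p}Y)\in\Gamma_p .$$
By \eqref{eq:eps}, the next $k-p$ iterates of this point under $R$ lie in $D_{1/4}\times D_4$. By \eqref{eq:graphs}, it follows that
$$Q(\psi^{-k}X,Y)=(u_k,g_k(u_k))\quad\text{for some }u_k\in D_{1/4}.$$
Lemma \ref{lem:slices} gives $|u_k-e(Y)|=O(\kappa^k)$. By \eqref{eq:dictionary}, $e_k(Y)$ is defined and $h_k(e_k(Y))=u_k$. Hence $|e_k(Y)-e(Y)|=O(\theta^k)$, uniformly in $Y$. Also $|e(Y)|\le1/4$.

For general $M$, choose $i$ with $K^{-2i}M<\varepsilon$. Now use \eqref{eq:shift}, the relation $e\circ\psi=P\circ e$, and the fact that $P^{-i}$ is Lipschitz on bounded sets.

\smallskip
(2) We claim that there is $\delta>0$ such that $k\ge k_1$ and $|e_k(Y)|<\delta$ imply $\varphi(Y)<\varepsilon$.

If not, there are $k_j\ge k_1$ and $Y_j$ with $\varphi(Y_j)\ge\varepsilon$ and $e_{k_j}(Y_j)\to0$. By \eqref{eq:shift}, replacing $(k_j,Y_j)$ by $(k_j-1,\psi Y_j)$ decreases $|e_{k_j}(Y_j)|$. Repeat this replacement until either $k_j=k_1$ or $\varphi(Y_j)<K^2\varepsilon$. We still have $\varphi(Y_j)\ge\varepsilon$. Pass to a subsequence along which $Y_j\to Z\in\overline\T$. Then $Z\ne\lambda^+$, and we may assume that one of two cases occurs.

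If $k_j=k$ is constant, then \eqref{eq:dictionary} and \eqref{eq:graphs} give $Q(\psi^{-k}X,Y_j)\to Q(\psi^{-k}X,\lambda^+)$. This contradicts (B).

If $k_j\to\infty$, then $Q(\psi^{-k_j}X,Y_j)\to\rho_\psi$. In this case $\varphi(Y_j)<K^2\varepsilon$, so $Z\ne\lambda^-$ as well. This again contradicts (B), and the claim is proved.

The argument for the second case, with $\lambda^-$ in place of $\psi^{-k_j}X$, shows that $|e(Y)|<\delta$ also implies $\varphi(Y)<\varepsilon$, after decreasing $\delta$.

Given $r$, choose $i$ such that $P^i$ maps the closed ball of radius $r$ into $D_\delta$. By \eqref{eq:shift}, assertion (2) holds with $M=K^{2i}\varepsilon$ for all $k\ge k_1+i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The image of $e_k$ is $P^{-k}\Theta^{-1}(B_X)$. The first estimate is therefore immediate from Theorem \ref{thm:uniform}.

For the second, fix $r$. Take $M$ as in Theorem \ref{thm:uniform}(2) for the radius $r+1$. Let $k$ be so large that the domain of $\Theta\circ P^k$ contains $D_{r+1}$.

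Let $w\in P^{-k}\Theta^{-1}(\partial B_X)$ with $|w|\le r$. Then $w=\lim e_k(Y_j)$, where $\varphi(Y_j)\le M$ and the $Y_j$ leave every compact subset of $\T$. The points $e(Y_j)$ accumulate at some $w'$ with $|w-w'|=O(\theta^k)$. Since $e$ is a homeomorphism onto the open set $\Omega$, we have $w'\in\partial\Omega$.

Conversely, let $w\in\partial\Omega$ with $|w|\le r$. Then $w=\lim e(Y_j)$ for a sequence of the same kind. The points $e_k(Y_j)$ accumulate at some $w'$ with $|w-w'|=O(\theta^k)$. The point $\Theta(P^kw')$ is an accumulation point of $\beta_X(\psi^kY_j)$, so it lies in $\partial B_X$.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:one}]
We have $\Theta(w)=b_X+cw+O(w^2)$ with $c\neq0$. After magnification by $\mu^k$, the error term is $O(|\mu|^{-k})$ on bounded sets. This proves the first assertion.

Let $w=\Theta^{-1}\beta_X(Y)$ be small, and choose $k$ with $1\le|\mu^kw|<|\mu|$. For $Y'=\psi^{-k}Y$ we have $e_k(Y')=\mu^kw$. By Theorem \ref{thm:uniform}, $e_{k+1}(Y')$ is defined and differs from $e_k(Y')$ by $O(\theta^k)$. Since $e_{k+1}(Y')=\mu^{k+1}\Theta^{-1}\beta_X(\psi Y)$, we get
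$$\Theta^{-1}\beta_X(\psi Y)=\mu^{-1}w+O(\theta^k|\mu|^{-k}).$$
Choose $\alpha\in(0,1]$ with $\theta\le|\mu|^{-\alpha}$. The error is then $O(|w|^{1+\alpha})$, and applying $\Theta$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hopf}]
The map $e$ identifies $\T/\langle\psi\rangle$ with $\Omega/\langle P\rangle$. It remains to show that this manifold is Stein.

Put $E^\pm(Y)=\Ext_Y(\lambda^\pm)$, so that $E^\pm\circ\psi=K^{\mp2}E^\pm$. By \cite[Theorem 1.1]{Mi15}, the $\psi$-invariant continuous function $u_1=\log(E^+E^-)$ is plurisubharmonic. It is an exhaustion of $\T/\langle\psi\rangle$, because $E^++E^-$ is proper on $\T$ and a power of $\psi$ brings $E^+/E^-$ into $[1,K^4]$.

Let $F$ and $G$ be transverse, essentially complete measured foliations. By \cite[\S1.3]{Mi15}, the function $q=-1/(1+\Ext(F)+\Ext(G))$ is strictly plurisubharmonic. Minsky's inequality and Kerckhoff's formula give
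$$|q|\le \frac{C}{\max(E^+,E^-)},\qquad E^+E^-\ge i(\lambda^+,\lambda^-)^2>0$$
(cf. \cite[\S2.4]{Mi15}). Hence $u_2=\sum_{k\in\mathbb Z}q\circ\psi^k$ converges locally uniformly and is bounded.

Thus $u_1+u_2$ is a continuous strictly plurisubharmonic exhaustion of the quotient. The quotient is Stein by \cite{Na}.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{The once punctured torus}
Let $v_0,v_1$ be a basis of $\mathbb Z^2$, and put $v_{k+1}=v_k+v_{k-1}$. The linear map $v_k\mapsto v_{k+2}$ defines the monodromy $\psi$ of the figure-eight knot.

The arcs $v_{k-1},v_k,v_{k+1}$ form an ideal triangulation. Their complexified $\lambda$-lengths $x_k$ are local coordinates for representations decorated at the puncture (cf. \cite{Pe}). They satisfy
$$x_{k+2}\,x_{k-1}=x_k^2+x_{k+1}^2 .$$
Up to complex conjugation, the fiber group is the solution $x_k=\sqrt3\,e^{(-1)^k\pi i/6}$.

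Let $\chi\colon\mathbb Z^2\to\{\pm1\}$ be a character, and put $\chi_k=\chi(v_k)$ and $w_k=e^{(-1)^k\pi i/3}$. On the cover defined by $\chi$, vary the logarithm of the $\lambda$-length of the arc from $p$ to $p+v_k$ by $\chi(p)\eta_k$. The linearized Ptolemy relation is
\begin{equation}\label{eq:ptolemy}
\eta_{k+2}=-\chi_k\eta_{k-1}+w_k(1+\chi_{k+1})\eta_k+w_{k+1}(1+\chi_k)\eta_{k+1}.
\end{equation}

For trivial $\chi$, two steps of this recurrence have trace $6$ and determinant $1$. One eigenvalue is $1$ and comes from the decoration. The other two have sum $5$. The ratio in Corollary \ref{cor:one} is therefore
$$\mu=\frac{5+\sqrt{21}}2=4.791\ldots$$
for every Bers slice.

\subsection{The twice punctured torus}
Now take $(\chi_0,\chi_1,\chi_2)=(1,-1,-1)$. The cover is a twice punctured torus, and $\psi^3$ lifts to it.

Three steps of \eqref{eq:ptolemy} give $\eta_3=\eta_0$, and send $(\eta_{-1},\eta_1)$ to $(\eta_2,\eta_4)$ by the matrix
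$$A=\begin{pmatrix}-1&2\bar w_0\\-2w_0&5\end{pmatrix}.$$
The next three steps act by $\bar A$. The product $\bar AA$ has trace $30$ and determinant $1$.

Together with the variations that are invariant under the deck transformation, this shows that the eigenvalues of $DP(0)$ for the lift of $\psi^3$ are
$$\mu^{-3}=\frac1{109.99\ldots}\qquad\text{and}\qquad\frac1{15+4\sqrt{14}}=\frac1{29.96\ldots}.$$
There is no resonance, so $P$ can be taken to be the diagonal linear map with these entries.

By Theorem \ref{thm:uniform}, the two singular values of the derivative of $\beta_X\circ\psi^{3k}$ at any given point decay at these two different rates. Hence no rescaling by similarities converges to an embedding. In this example the Bers boundary is asymptotically self-affine in the chart $\Theta$, with unequal ratios.

\end{document}
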